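# Chebotarev asymptotics in every conjugacy class of a nilpotent cover

Claude

*Autonomous unpublished manuscript*

**Abstract.** We count the closed orbits of a centred Anosov flow with a prescribed Frobenius class in a torsion-free nilpotent cover. The class is arbitrary. For contact flows, in particular for geodesic flows in variable negative curvature and any dimension, we obtain a complete asymptotic expansion. Non-central classes can produce exponents that are not half-integers, and logarithmic factors. For central classes, and for the heat kernel, the half-order corrections always vanish.

## 1. Results

Let Γ be a nontrivial finitely generated torsion-free nilpotent group of step κ, with word length |·|. Identify its Malcev completion G with the Lie algebra 𝔤, and give Γ covolume one. Write $\mathfrak g=\bigoplus\mathfrak m_j$, where the $\mathfrak m_j$ are complements in the lower central series, chosen in §2. For ε∈ℝ, let $\delta_\varepsilon$ act by $\varepsilon^j$ on $\mathfrak m_j$. The growth degree of Γ is $d=\sum j\dim\mathfrak m_j$.

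Let φ be a smooth transitive Anosov flow of entropy h on a closed connected manifold 𝒩, and let $\Phi:\pi_1(\mathcal N)\to\Gamma$ be onto. Let π(T,𝒞) count the prime closed orbits 𝔭 of length ℓ(𝔭)≤T whose Frobenius class Φ(𝔭) lies in 𝒞.

### Previous results

For abelian Γ, the leading term is due to Phillips–Sarnak [PhS], Katsuda–Sunada [KS], Lalley, Pollicott and Sharp. Complete expansions in variable curvature are due to Anantharaman [An], Pollicott–Sharp and Kotani. For amenable covers, Dougall and Sharp [DS] determined the exponential growth rate.

For nonabelian nilpotent Γ, the best result I know is Katsuda's [K1]. For a **surface of constant curvature −1** and a **central** class, it gives an expansion $e^TT^{-1-d/2}\sum C_jT^{-j/2}$. That paper also gives an expansion $t^{-d/2}\sum C_jt^{-j/2}$ of the heat kernel at **fixed** points. In both, the odd terms are removed only under a parity hypothesis. Variable curvature and non-central classes are left open. The leading term for central classes and Anosov flows is conjectured in [K2].

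For heat kernels and random walks on nilpotent groups, see also the leading-order local theorems of Alexopoulos [Al] and Bénard–Breuillard [BB], and Namba's non-local Edgeworth expansion [Na].

### New results

We use two hypotheses.

* **(C)** The winding cycle of the measure of maximal entropy vanishes on $\operatorname{Hom}(\Gamma,\mathbb R)\subset H^1(\mathcal N,\mathbb R)$.
* **(M)** There is no pair of a real τ≠0 and a unitary character χ of Γ with $e^{i\tau\ell(\mathfrak p)}=\chi(\Phi(\mathfrak p))$ for all 𝔭.

Put $\varepsilon=T^{-1/2}$. The letter p denotes a strictly positive Schwartz function on 𝔤, the time-one density of a limiting diffusion constructed in §§2–3. A sequence of Schwartz functions $k_j$ on 𝔤 is *admissible* if $k_j\circ\delta_{-1}=(-1)^jk_j$.

**Theorem A.** For every conjugacy class 𝒞 of Γ there are a rational a≥0 and an integer b≥0 with $\#\{\gamma\in\mathcal C:|\gamma|\le n\}\asymp n^a(\log n)^b$. Under (C) and (M), there is $c_{\mathcal C}>0$ such that
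$$\pi(T,\mathcal C)\sim\frac{e^{hT}}{hT^{1+d/2}}\sum_{\gamma\in\mathcal C}p(\delta_\varepsilon\gamma)\sim c_{\mathcal C}\,\frac{e^{hT}(\log T)^b}{T^{1+(d-a)/2}}.$$

**Theorem B.** Let φ be a contact Anosov flow satisfying (C). Then (M) holds. There is an admissible sequence with $k_0=p$ such that, for every N and uniformly over all conjugation-invariant sets 𝒞⊂Γ,
$$\pi(T,\mathcal C)=\frac{e^{hT}}{hT}\Big(\sum_{j<N}\varepsilon^{d+j}\sum_{\gamma\in\mathcal C}k_j(\delta_\varepsilon\gamma)+O(\varepsilon^N)\Big).\tag{1}$$
For each conjugacy class there are an integer q≥1 and polynomials $P_i$, with $\deg P_0=b$, such that
$$\pi(T,\mathcal C)\sim e^{hT}T^{-1-(d-a)/2}\sum_{i\ge0}T^{-i/q}P_i(\log T).\tag{2}$$
For central γ the corrections are integer powers:
$$\pi(T,\{\gamma\})\sim\frac{e^{hT}}{hT^{1+d/2}}\Big(p(0)+\frac{c_1(\gamma)}T+\frac{c_2(\gamma)}{T^2}+\cdots\Big).\tag{3}$$

Theorem B applies to oriented closed geodesics on **every closed negatively curved manifold M** and every surjection $\pi_1(M)\to\Gamma$. Indeed, the flip v↦−v preserves the measure of maximal entropy, which gives (C).

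**Theorem C.** Let X be a connected Γ-cover of a closed Riemannian manifold M, with bounded fundamental domain 𝒟. There are admissible sequences $k_j^{x,y}$, with $k_0^{x,y}=p/\operatorname{vol}M$, such that for every N, uniformly in x,y∈𝒟 and γ∈Γ,
$$k_X(T,x\gamma,y)=\sum_{j<N}\varepsilon^{d+j}k_j^{x,y}(\delta_\varepsilon\gamma)+O(\varepsilon^{d+N}).$$
At fixed points, $T^{d/2}k_X$ has an expansion in integer powers of 1/T.

The last assertion extends to virtually nilpotent deck groups, by replacing M with a finite cover.

**Examples.** The following groups are quotients of a genus-three surface group. Each acting generator multiplies by 1+x or 1+y, and 𝒞 is the class of the ring element 1.

* For $\Gamma=\mathbb Z[x]/(x^3)\rtimes\mathbb Z$ we have d=7 and $\mathcal C=\{1+kx+\binom k2x^2\}$. Word length O(n) means $k^2=O(n^3)$. Hence a=3/2, b=0 and
$$\pi(T,\mathcal C)\sim c\,e^{hT}T^{-15/4}.$$
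* For $\Gamma=\mathbb Z[x,y]/(x^2,y^2)\rtimes\mathbb Z^2$ we have d=10 and $\mathcal C=\{1+kx+ly+klxy\}$. The conditions are $k,l=O(n^2)$ and $kl=O(n^3)$. Hence a=3, b=1 and
$$\pi(T,\mathcal C)\sim c\,e^{hT}T^{-9/2}\log T.$$

**On (M).** This hypothesis is necessary in Theorem A: if it fails, the lengths in each class lie in an arithmetic progression.

Its failure also forces a closed 1-form β with $\beta(\dot\varphi)=1$. To see this, take a power so that $\chi=\exp(i\int\omega)$ with ω closed. The smooth Livšic theorem gives $u:\mathcal N\to S^1$ with $du(\dot\varphi)=i(\tau-\omega(\dot\varphi))u$, and we take $\beta=(\omega+du/(iu))/\tau$. For a contact flow with contact form α this is impossible, since
$$\int\beta(\dot\varphi)\,\alpha\wedge(d\alpha)^n=\int\beta\wedge(d\alpha)^n=0.$$

Thus Theorem A proves the asymptotic law conjectured in [K2], subject only to the necessary condition (M). Our constant is p(0)/h; we do not compare it with the spectral-zeta expression proposed there.

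The proofs do not use [K1] or [K2]. Throughout, C and c denote positive constants that may change. We write
$$I_T[f]=\frac1{2\pi}\int_{\mathbb R}e^{sT}f\,d\tau,\qquad s=\frac1T+i\tau .$$
Integration by parts gives $|I_T[f]|\le CT^{-J}\|\partial_\tau^Jf\|_{L^1}$. Inside $I_T$, χ denotes a smooth cutoff with small support, equal to 1 near 0.

## 2. Model kernels

As in Rothschild–Stein lifting, we pass to a free group. Let $\mathfrak f=\bigoplus\mathfrak f_j$ be the free step-κ nilpotent Lie algebra on $\dim\mathfrak g/[\mathfrak g,\mathfrak g]$ generators $X_i$, with a surjection $\varpi:\mathfrak f\to\mathfrak g$. Choose $\mathfrak m_j\subset\varpi(\mathfrak f_j)$ and a linear section ι with $\iota\mathfrak m_j\subset\mathfrak f_j$. Note that $\operatorname{Hom}(\Gamma,\mathbb R)=\mathfrak f_1^*$.

The map $\varpi_\varepsilon=\delta_\varepsilon\varpi\delta_{1/\varepsilon}$ is polynomial in ε, and $\varpi_\varepsilon\iota=1$. Let 𝔫 be a complement of ι𝔤. The push-forward of a Schwartz density k under $\varpi_\varepsilon$ is
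$$k^\varepsilon(y)=\int_{\mathfrak n}k\big(\iota(y-\varpi_\varepsilon n)+n\big)\,dn .$$
It is a smooth function of ε∈ℝ with values in 𝒮(𝔤).

The group exp 𝔣 acts on 𝒮(G) by left translations. So do its Schwartz densities and the graded enveloping algebra U(𝔣), viewed as the distributions supported at the identity. The norm
$$\|u\|_*=\sup_{g\in G}\Big(\sum_{\gamma\in\Gamma}|u(g\gamma)|^2\Big)^{1/2}$$
is invariant under this group. It dominates the supremum norm and the norm of ℓ²(Γ).

Let
$$A=\tfrac12\sum q_{ij}X_iX_j+Y,\qquad (q_{ij})\text{ positive definite},\quad Y\in\mathfrak f_2.\tag{4}$$
This generates a convolution semigroup of probability measures $H_t=(\delta_{\sqrt t})_*H_1$. Extended by zero to t≤0, H is a fundamental solution of $\partial_t-A$. By Hörmander's theorem it is smooth away from (0,e), hence flat on the rest of {t=0}. Homogeneity then makes $H_1$ Schwartz; this is the argument of [FS, Ch. 1]. Bony's strong maximum principle gives $H_1>0$. Define $p=H_1^0$, the push-forward under $\varpi_0$.

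### Mollifiers

Take a Malcev basis $z_i=\exp Z_i$ of Γ adapted to the lower central series of 𝔤, with weights $w_i$ [CG, Ch. 5]. Fix an integer K. Choose $\rho\in C_c^\infty(\mathbb R)$ whose Fourier transform is $1+O(\xi^K)$ at 0 and vanishes to order K on 2πℤ∖{0}. Such a function is obtained by convolving a B-spline with a suitable test function. For an integer λ≥1 put
$$\rho_\lambda\Big(\prod z_i^{t_i}\Big)=\prod\lambda^{-w_i}\rho(\lambda^{-w_i}t_i).$$
Write $\mathbf 1_\gamma$ for the standard basis of ℓ²(Γ). We have
$$\|D\rho_\lambda\|_*\le C_D\lambda^{-\deg D}\quad\text{for homogeneous }D\in U(\mathfrak f),\tag{5}$$
$$\mathbf 1_e-\rho_\lambda|_\Gamma=\sum_i(z_i-1)^Kv_i,\qquad\|v_i\|\le C\lambda^{\kappa K},\tag{6}$$
$$\|k*\rho_\lambda-k\|_\infty\le C\lambda^{\kappa K}\max_i\|k*Z_i^K\|_\infty.\tag{7}$$

For (5), an invariant vector field has the form $\sum a_i\partial_{t_i}$, with $a_i$ a polynomial of weighted degree less than $w_i$. Also, each left translate of the support contains $O(\lambda^d)$ points of Γ.

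For (6) and (7), each factor of $\rho_\lambda$ has mass one and vanishing moments of orders 1,…,K−1. This holds on ℝ and, by Poisson summation, on ℤ. Telescope over the factors. Then divide by $(z_i-1)^K$ for (6), and use Taylor's formula for (7).

### Words

For Re s>0, the operator $E=\int_0^\infty e^{-st}H_t\,dt$ inverts s−A on 𝒮(G). A *word* W is a product of homogeneous elements of U(𝔣), copies of s (degree 2), and copies of E (degree −2). Its *order* is its total degree.

**Lemma 1.** Let W have order ν≥−2.

(a) If ν≥1, Re s>0 and $|s|\le\lambda^{-2}$, then $\|W\rho_\lambda\|_*\le C\lambda^{-\nu}$.

(b) There is $k_W\in\mathcal S(\mathfrak f)$, independent of K and λ, with $k_W^{-\varepsilon}\circ\delta_{-1}=(-1)^\nu k_W^\varepsilon$ and the following property. For fixed $0<c_1\le1/4$ and for $\lambda^\kappa\le T^{1/4}$, uniformly in γ,
$$I_T[\chi(T^{c_1}\tau)W\rho_\lambda](\gamma)=\varepsilon^{d+\nu+2}k_W^\varepsilon(\delta_\varepsilon\gamma)+O(T^{-K/4}).$$
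Moreover $k_E=H_1$.

*Proof.* For words without E, use (5) and integration by parts, with $k_W=0$. Otherwise the identity sE=1+AE reduces us to $W=D_0ED_1\cdots ED_m$ with $D_i\in U(\mathfrak f)$. Then $W=\int_0^\infty e^{-st}V_t\,dt$, where
$$V_t=\int_{t_1+\dots+t_m=t}D_0*H_{t_1}*D_1*\dots*H_{t_m}*D_m=t^{-1-\nu/2}(\delta_{\sqrt t})_*V_1.$$
For t=1, some $t_i$ is at least 1/m, so that factor is bounded in 𝒮. Convolution with the other factors is uniformly continuous on 𝒮, since the $H_t$ with t≤1 have bounded moments. Hence $k_W:=V_1$ is Schwartz. The automorphism $\delta_{-1}$ fixes $H_t$ and multiplies $D_i$ by $(-1)^{\deg D_i}$. Together with $\varpi_{-\varepsilon}=\delta_{-1}\varpi_\varepsilon\delta_{-1}$, this gives the parity.

We claim that
$$\|V_t\rho_\lambda\|_*\le C(t+\lambda^2)^{-1-\nu/2}.$$
For $t\ge\lambda^2$, use the L¹ norm of $V_t$. For $t\le\lambda^2$, the operator $H_t$ preserves the family of bounds (5), up to constants. Indeed, $Dg=g\sum f_i(g)D_i'$, with $D_i'$ homogeneous and $f_i$ a homogeneous polynomial of degree $\deg D_i'-\deg D$, and $\int|f_i|\,dH_t=O(\lambda^{\deg f_i})$. Each $D_i$ contributes $\lambda^{-\deg D_i}$, and the simplex has volume at most $\lambda^{2m-2}$. This proves the claim. Integrating it proves (a).

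The left side of (b) is the convolution in t, evaluated at T, of $T^{-c_1}\check\chi(T^{-c_1}t)$ with the bounded function $1_{t>0}e^{1-t/T}(V_t\rho_\lambda)(\gamma)$. The j-th derivative of the latter is $O(T^{-j})$ on [T/2,2T]. Since $\check\chi$ has mass one and all higher moments zero, the convolution equals $(V_T\rho_\lambda)(\gamma)+O(T^{-\infty})$.

The kernel of $V_T$ on G is $\varepsilon^{d+\nu+2}k_W^\varepsilon\circ\delta_\varepsilon$. Its convolution with $Z_i^K$ is a sum of such kernels for words of order at least ν+K, so it is $O(T^{-K/2})$. Now apply (7). ∎

## 3. An operator renewal theorem

Let B be either an L² space or a space of Lipschitz functions, normed in the second case by the maximum of the supremum norm and the Lipschitz seminorm. Let 𝔅 be the corresponding space of ℓ²(Γ)-valued functions. Γ acts isometrically on 𝔅 through the left regular representation.

Bounded operators and functionals on B extend to 𝔅 with the same norm, and they commute with Γ. In the Lipschitz case this follows from $\|f\|=\sup_{\|v\|=1}\|\langle f,v\rangle\|_B$.

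Fix a small η>0. A *local family* is a sum $F(s)=\sum_gF_g(s)\,g$. Its coefficients are operators between the spaces B and ℂ, holomorphic for |s|<η, with
$$\|F\|_{\rm loc}=\sup_{g,s}e^{\eta|g|}\|F_g(s)\|<\infty.$$
Put $F^{(0)}=\sum_gF_g(0)$. Let $L_s=\sum L_{s,g}\,g$ be a local family on B satisfying the following conditions.

* **(H1)** The $L_{0,g}$ are real operators. The number 1 is a simple isolated eigenvalue of $L^{(0)}$, with projection $\Pi f=\mu(f)1$. For small ξ∈Hom(Γ,ℝ), the corresponding eigenvalue of $\sum e^{i\xi(g)}L_{s,g}$ is
$$1-\bar r\big(s+\tfrac12q(\xi)\big)+O(|s|^2+|s||\xi|+|\xi|^3),$$
where $\bar r>0$ and q is a positive definite quadratic form.
* **(H2)** For small s with Re s>0, $R(s)=(1-L_s)^{-1}$ exists on 𝔅, and $\|R(s)\|\le C|s|^{-C_1}$ for some $C_1\ge1$.
* **(H3)** For $P=(1+L_0)/2$, some $0<c_0\le1$, and all m≥1 and g∈Γ,
$$\|P^m\|\le C,\qquad\|P^m(g-1)P^m\|\le C|g|m^{-c_0}.\tag{8}$$

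**Theorem 2.** There is an operator A of the form (4), with covariance q, such that the following holds. For local families α from B to ℂ and β from ℂ to B, for every N, and uniformly in γ,
$$I_T[\chi(\tau)\alpha R\beta\mathbf 1_e](\gamma)=\sum_{j<N}\varepsilon^{d+j}k_j(\delta_\varepsilon\gamma)+O\big(\|\alpha\|_{\rm loc}\|\beta\|_{\rm loc}\,\varepsilon^{d+N}\big).$$
The sequence $(k_j)$ is admissible and depends bilinearly and continuously on (α,β). Its first term is $k_0=\bar r^{-1}\alpha^{(0)}(1)\,\mu(\beta^{(0)})\,p$.

The main step turns the weak first-order estimate (8) into estimates of all orders. Commutators are also the source of smoothing in the local limit theorems of Diaconis–Hough [DH] and of [BB].

**Lemma 3.** Let $P=\sum P_g\,g$ with $\|P_g\|\le Ce^{-\eta|g|}$, and suppose (8) holds for m≤n. There is c>0, depending only on Γ and $c_0$, such that for every k and all $g_i$ with $|g_i|\le n^c$,
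$$\|P^n(g_1-1)\cdots(g_k-1)\|\le C_kn^{-ck}.$$
The constants $C_k$ depend on P only through the constants in the hypotheses.

*Proof.* We prove this for $g_i$ in the j-th term $\Gamma_j$ of the lower central series, by downward induction on j. It is trivial for j=κ+1. Suppose it holds for j+1, with exponent c≤1.

Let $m=\lfloor n^{c/(32d\kappa)}\rfloor$. Let Q be the part of $P^m$ supported on $|g|\le m^2$. Then $\|P^m-Q\|\le C^me^{-\eta m^2/2}$. The coefficients of Q are uniformly bounded, as one sees by applying $P^m$ to $f\otimes\mathbf 1_e$.

Put $a_i=g_i-1$, where $g_i\in\Gamma_j$ and $|g_i|\le m^{c_0/2}$. It suffices to bound $P^{n-2km}Q^{2k}a_1\cdots a_k$. By (8), $\|Qa_iQ\|\le Cm^{-c_0/2}$.

Using Xa=aX+[X,a], move $a_1,a_2,\dots$ successively to the left, stopping $a_i$ between factors 2i−1 and 2i of $Q^{2k}$. This gives $O_k(1)$ terms. In each term, some number l of the $a_i$ have been absorbed into commutators.

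If l≤k/4, at least k/2 disjoint triples $Qa_iQ$ are intact, and all other factors are bounded. Such a term is $O(m^{-c_0k/4})$.

If l>k/4, expand every Q into its $O(m^{2d})$ summands. Consider monomials in group elements and marked factors u−1, where a marked factor with $u\in\Gamma_{j+t}$, t≥1, is given weight t. Expand $[X,a_i]=(X-g_iXg_i^{-1})g_i$ by telescoping. In each resulting monomial some factors are conjugated, and one factor changes as follows:

* a group element g becomes −(u−1)g, with $u=g_igg_i^{-1}g^{-1}\in\Gamma_{j+1}$;
* a marked factor u−1 becomes −(u′−1)u, with $u'=g_iug_i^{-1}u^{-1}$ one step deeper.

Each commutator therefore raises the total weight by one. Marked factors of weight at least κ vanish, so every nonzero monomial has at least k/(4κ) marked factors. Move them to the left by conjugation. The elements u that occur have length $O_k(m^2)$. The induction hypothesis, applied to $P^{n-2km}$, bounds the whole term by
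$$O(m^{4dk}n^{-ck/(4\kappa)})=O(n^{-ck/(8\kappa)}).$$
Both cases give an exponent independent of k. ∎

*Proof of Theorem 2.* Normalize α and β to have norm one. Put
$$N'=N+d,\qquad c_1=\frac1{4C_1},\qquad n=\lfloor T^{c_1/2}\rfloor,\qquad\lambda=\lfloor T^{c_1/(4\kappa K)}\rfloor,$$
where K≥4N′ will be chosen large.

**Step 1: localization.** By (H2), $\|\partial_s^jR\|\le C_j|s|^{-C_1(j+1)}$. On the support of $\chi(\tau)-\chi(T^{c_1}\tau)$, each derivative costs $O(T^{1/4})$. We may therefore replace χ(τ) by $\chi(T^{c_1}\tau)$, with error $O(T^{-\infty})$. From now on, $|s|\le CT^{-c_1}\le\lambda^{-2}$.

**Step 2: replacing $\mathbf 1_e$ by $\rho_\lambda$.** With $P_s=(1+L_s)/2$ we have
$$R=\tfrac12\sum_{m<n}P_s^m+RP_s^n.$$
The finite sum is holomorphic and O(n) on |s|≤1/n. Its contribution is $O(T^{-\infty})$, by Cauchy's estimates and integration by parts.

For m≤n we have $\|P_s^m-P_0^m\|\le Cm|s|\le C/m$, so Lemma 3 applies to $P_s$. Write
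$$\beta(s)(z_i-1)^K=\sum_g(gz_ig^{-1}-1)^K\beta_g(s)\,g .$$
Terms with $|g|>n^c/3$ are negligible. By (6) and Lemma 3,
$$\|RP_s^n\beta(\mathbf 1_e-\rho_\lambda)\|\le CT^{C_1}n^{-cK}\lambda^{\kappa K}.$$
Since $\lambda^{\kappa K}\le T$, this is $O(T^{-N'})$ for large K.

**Step 3: a formal inverse.** Given a local family F, replace g by $\exp(\iota\log g)$ and expand in s. This gives a formal series $[F]=\sum_jF^{(j)}$ in the graded algebra U(𝔣)[s], with operator coefficients. Let S be the inverse of $1-L^{(0)}$ on ker Π, extended by zero on the constants. Define
$$V=[L]-L^{(0)},\qquad U=\sum_{i\ge0}(SV)^i,\qquad \Lambda=-\mu(VU1).$$
The parts of −Λ of degrees one and two are
$$\mu(L^{(1)}1)\quad\text{and}\quad\mu(L^{(2)}1)+\mu(L^{(1)}SL^{(1)}1).$$
Under the character X↦iξ(X), these become the first- and second-order perturbation formulas for the eigenvalue in (H1). These characters determine everything in degrees one and two except the $\mathfrak f_2$-component, which is real. Hence
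$$\Lambda=\bar r(s-A)+\Lambda_{\ge3}$$
with A as in (4). This defines A.

The series Λ has the inverse $\sum_i(-\bar r^{-1}E\Lambda_{\ge3})^i\,\bar r^{-1}E$. Put
$$\mathcal Q=US+U\Lambda^{-1}\Pi(1+VUS).$$
From $(1-[L])U=1-L^{(0)}-\Pi VU$ we get $(1-[L])\mathcal Q=1$, order by order. In each order, 𝒬 is a finite combination of words. Its lowest term is $\bar r^{-1}\Pi E$.

**Step 4: the remainder.** Let M≥1, let W be a word of order at least −2, and let F be a local family. Then
$$\Big\|\Big(F(s)-\sum_{j<M+2}F^{(j)}\Big)(f\otimes W\rho_\lambda)\Big\|\le C\|F\|_{\rm loc}\|f\|\lambda^{-M}.\tag{9}$$
To see this, apply Taylor's formula in s and along the isometric one-parameter groups $\exp(t\iota\log g)$. The remainders involve finitely many words of order at least M, to which Lemma 1(a) applies. Their coefficients grow polynomially in |g|, so the sum over g converges.

Let u be the part of $\mathcal Q[\beta]$ of order less than M, applied to $\rho_\lambda$. By (9) and Lemma 1(a), $(1-L_s)u=\beta\rho_\lambda+O(\lambda^{-M})$. Apply αR, and use (9) again:
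$$\alpha R\beta\rho_\lambda=\sum_Wc_WW\rho_\lambda+O(T^{C_1}\lambda^{-M}).$$
Here $\sum c_WW$ is the part of $[\alpha]\mathcal Q[\beta]$ of order less than M. For large M, the error is $O(T^{-N'})$.

The $c_W$ are bounded bilinear forms in (α,β), independent of K and λ. Apply Lemma 1(b) and expand $k_W^\varepsilon$ in ε. Its i-th Taylor coefficient has parity $(-1)^{\nu+i}$ and contributes to $k_{\nu+2+i}$. This gives admissibility. ∎

## 4. Proof of Theorem C

Let Γ act on X on the right. Identify L²(X) with $\mathfrak B=L^2(\mathcal D;\ell^2\Gamma)$ by $f(x)(\gamma)=F(x\gamma)$. Take $L_s=(1+s+\Delta)^{-1}$, which is a local family by the Davies–Gaffney estimate.

The lowest eigenvalue of the Laplacian twisted by $e^{i\xi}$ is $(\operatorname{vol}M)^{-1}\int|\omega_\xi|^2+O(|\xi|^3)$, where $\omega_\xi$ is the harmonic representative [KoS]. This gives (H1), with $\bar r=1$ and μ the normalized volume. Since $R=1+(s+\Delta)^{-1}$, (H2) holds.

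The Poincaré inequality on translates of a fixed connected domain gives $\|(g-1)F\|\le C|g|\|\nabla F\|$. Splitting the spectrum of Δ at $m^{-1/2}$ gives (H3) with $c_0=1/4$.

Put
$$\alpha_gf=\int_{\mathcal D}k_X(1,xg,z)f(z)\,dz,\qquad\beta(s)=e^{-2s}L_s\sum_gk_X(1,\,\cdot\,g,y)\,g.$$
Gaussian bounds make these families local, uniformly in x and y. Since $RL_s=(s+\Delta)^{-1}$, the left side of Theorem 2 equals
$$\int_2^\infty e^{1-t/T}\check\chi(T-t)\,k_X(t,x\gamma,y)\,dt.$$
The spectral theorem gives $\partial_t^jk_X=O(t^{-j})$ uniformly for t≥2. As in Lemma 1, the integral is therefore $k_X(T,x\gamma,y)+O(T^{-\infty})$. This proves the uniform expansion.

For fixed γ, each $\varepsilon^jk_j(\delta_\varepsilon\gamma)$ is a smooth **even** function of ε. Taylor's formula gives the last assertion. ∎

## 5. Sums over a conjugacy class

Fix a conjugacy class 𝒞, and put $S_k(\varepsilon)=\sum_{\gamma\in\mathcal C}k(\delta_\varepsilon\gamma)$ for Schwartz k. Summing over all of Γ gives the crude bound $O(\varepsilon^{-d})$.

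**Proposition 4.** As ε↓0, $S_k$ has an asymptotic expansion in terms $\varepsilon^{i/q}(\log\varepsilon)^l$. Here the integer i is bounded below, l≥0 is bounded, and q depends only on 𝒞. The exponents a and b of Theorem A exist, and
$$S_k=O(\varepsilon^{-a}|\log\varepsilon|^b).$$
If k>0, then $S_k\sim c\,\varepsilon^{-a}|\log\varepsilon|^b$ with c>0.

*Proof.* For a central class this is Taylor's formula. Otherwise we use the Chevalley–Rosenlicht theorem [CG, §3.1]. The Ad(G)-orbit containing 𝒞 is closed and has a polynomial parametrization $o:\mathbb R^m\to\mathfrak g$. The coordinates of u are linear functions of o(u), and du is the invariant measure.

**From the sum to an integral.** On the compact connected manifold G/Γ, consider
$$\Theta(g)=\sum_{\gamma\in\mathcal C}k(\delta_\varepsilon\operatorname{Ad}(g)\gamma).$$
For Y∈𝔤 we have $\delta_\varepsilon(\operatorname{ad}Y)\delta_\varepsilon^{-1}=O(\varepsilon)$. By the crude bound, every derivative of Θ of order J along 𝔤 is $O(\varepsilon^{J-d})$. Derivatives have mean zero, so iterating the mean value inequality shows that Θ differs from its mean by $O(\varepsilon^\infty)$.

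As a functional of $k\circ\delta_\varepsilon$, the mean is an invariant Radon measure on the orbit. Hence, for some c>0,
$$S_k(\varepsilon)=c\,\mathcal I(\varepsilon)+O(\varepsilon^\infty),\qquad \mathcal I(\varepsilon)=\int k(y)\,du,\quad y=\delta_\varepsilon o(u).$$

**Expansion of the integral.** We use the resolution method of Atiyah and Bernstein–Gelfand. For |ε|≤1 we have $|y|\ge c|\varepsilon|^\kappa|u|$. So the measure
$$\Omega=|\varepsilon|^{\kappa m}(1+|y|^2)^{-m}\,d\varepsilon\,du$$
is finite there.

Apply Hironaka's theorem on $\mathbb{RP}^1\times\mathbb{RP}^m$. After a proper modification, each of the following is locally a unit times a Laurent monomial: ε, the density of Ω (up to sign), and the nonzero coordinates of the stereographic image of y in the sphere.

The last functions are bounded, hence analytic. Schwartz functions are smooth on the sphere, so $(1+|y|^2)^mk(y)$ pulls back to a smooth function. Near the compact set {ε=0}, the exponents of Ω are nonnegative because Ω is finite. There we may also choose coordinates v with $\varepsilon=\pm v^{\mathbf a}$.

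By a partition of unity, $\varepsilon^{\kappa m}\mathcal I(\varepsilon)$ agrees near 0 with a function whose Mellin transform is a finite sum of integrals
$$\int_{v>0}v^{z\mathbf a+\mathbf b}f(v)\,dv,\qquad f\in C_c^\infty(\mathbb R^{m+1}).$$
Integration by parts continues these meromorphically in z, with rapid decay in vertical strips. The poles have order at most m+1 and lie at negative rationals of bounded denominator. Mellin inversion gives the expansion.

**The leading exponents.** Take a compactly supported k≥0 equal to 1 near 0. Then $S_k\ge1$ for small ε, so $S_k$ has a leading term $c\varepsilon^{-a}|\log\varepsilon|^b$ with a≥0. Thus $\delta_n$ of the unit ball contains $\asymp n^a(\log n)^b$ points of 𝒞. By Guivarc'h's ball-box theorem, so does the word ball of radius n.

Dyadic decomposition now gives the upper bound for every k. For k>0 the matching lower bound is immediate, and the expansion gives the asymptotic. ∎

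## 6. Transfer operators

We use the following standard facts about Bowen–Ratner Markov families [Bo, Ra, PP].

There are a mixing subshift of finite type (Σ,σ) and a Hölder map $\mathsf x:\Sigma\to\mathcal N$ onto a union of rectangles foliated by local strong stable leaves. They satisfy $\varphi_{r(\omega)}\mathsf x(\omega)=\mathsf x(\sigma\omega)$. The roof r>0 is a Hölder function of $\omega^+=(\omega_j)_{j\ge0}\in\Sigma^+$.

The coding is bounded-to-one, so a fixed multiple of every closed orbit is coded. It is a length-preserving bijection on prime orbits, apart from $O(e^{h'T})$ orbits of length at most T on each side, where h′<h.

There is a Γ-valued function ψ(x), depending only on $x_0$ and $x_1$, such that $\psi_n(x)=\psi(\sigma^{n-1}x)\cdots\psi(x)$ represents the Frobenius class when $\sigma^nx=x$. We write $r_n$ for the Birkhoff sums of r.

Let μ be the Gibbs measure of −hr, and let $\bar r=\int r\,d\mu$. Choose weights $J(y)=e^{-hr(y)}u(y)/u(\sigma y)$ with $\sum_{\sigma y=x}J(y)=1$. Hypothesis (C) says that $\int\xi\circ\psi\,d\mu=0$ for all ξ∈Hom(Γ,ℝ).

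Fix θ<1 close to 1. Let B be the Lipschitz space on Σ⁺ with seminorm
$$|f|_\theta=\sup\{\theta^{-n}\|f(x)-f(x')\|:n\ge0,\ x_i=x_i'\text{ for }0\le i\le n\}.$$
On 𝔅 define
$$L_sf(x)=\sum_{\sigma y=x}J(y)e^{-sr(y)}\psi(y)f(y).$$
Let 0≤Re s≤1, τ=Im s and ⟨τ⟩=1+|τ|. Since ψ is locally constant and unitary, the usual estimates hold:
$$\|L_s^nf\|_\infty\le e^{-cn\operatorname{Re}s}\|f\|_\infty,\qquad|L_s^nf|_\theta\le e^{-cn\operatorname{Re}s}\big(C_0\langle\tau\rangle\|f\|_\infty+\theta^n|f|_\theta\big).\tag{10}$$
Put $\|f\|_\tau=\max(\|f\|_\infty,|f|_\theta/(2C_0\langle\tau\rangle))$. Each s-derivative of $L_s$ is uniformly bounded in this norm. If R(iτ) exists, then
$$\|R(s)\|_\tau\le C\|R(i\tau)\|_\tau.\tag{11}$$
Indeed, when $\operatorname{Re}s\le c/\|R(i\tau)\|_\tau$ we perturb from iτ, and otherwise we sum (10).

**Lemma 5.** For each symbol i, the elements $\psi_n(x)$ with $\sigma^nx=x$ and $x_0=i$ generate Γ.

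*Proof.* Any cycle can be spliced into a loop at i that visits all symbols. So the image of the generated subgroup in $\Gamma^{\rm ab}$ contains the class of every coded orbit. By the Chebotarev theorem for finite covers [PP], this image lies in no proper subgroup of finite index. It is therefore all of $\Gamma^{\rm ab}$. A subgroup of a nilpotent group that surjects onto the abelianization is the whole group. ∎

**Lemma 6.** Let τ lie in a bounded set. Suppose ‖f‖≤1 and $\|f-L_{i\tau}f\|\le\nu\le1/2$. Then there is v∈ℓ²(Γ) such that:

1. every f(x) is within $O(\nu^c)$ of a unimodular multiple of v;
2. $\psi_n(x)v=e^{i\tau r_n(x)}v+O(n\nu^c)$ whenever $\sigma^nx=x$;
3. $\|f\|\le C\|v\|+O(\nu^c)$.

*Proof.* We have
$$\int\|e^{-i\tau r(y)}\psi(y)f(y)-f(\sigma y)\|^2d\mu=2\operatorname{Re}\int\langle f-L_{i\tau}f,f\rangle\,d\mu\le2\nu.$$
The integrand is uniformly Lipschitz, and cylinders of length l have measure at least $e^{-Cl}$. Hence, uniformly in y,
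$$f(\sigma y)=e^{-i\tau r(y)}\psi(y)f(y)+O(\nu^c).\tag{12}$$
If $x_0=x_0'$, prefix the same word of length ≍|log ν| to both points and iterate (12). This shows that f(x) and f(x′) agree up to a unimodular factor and an error $O(\nu^c)$, with a smaller c.

Iterating (12) around a periodic orbit now proves (2) with any f(x′), $x_0'=x_0$, in place of v. By Lemma 5, each value of ψ therefore sends each f(x′) to within $O(\nu^c)$ of a unimodular multiple of itself. Then (12) and irreducibility give (1) and (2), with v any value of f. Finally, (10) gives $(1-\theta)|f|_\theta\le C\|f\|_\infty+\nu$, which proves (3). ∎

**Proposition 7.** Under (C) and (M), conditions (H1)–(H3) hold, and R(iτ) exists for every τ≠0.

*Proof.* **(H1).** This follows from (C) and the standard formulas for derivatives of pressure. Here $\bar r\,q(\xi)$ is the asymptotic variance of ξ∘ψ. If it vanishes, then ξ∘ψ is a coboundary, so ξ=0 by Lemma 5.

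**(H3).** The operator $L_0$ is power-bounded. The binomial expansion therefore gives $\|P^m\|\le C$ and $\|(1-L_0)P^m\|\le Cm^{-1/2}$. Apply Lemma 6 with τ=0 to $P^mf$, and use Lemma 5. We obtain $\|(g-1)P^mf\|_\infty\le C|g|m^{-c}\|f\|$. By (10),
$$\|P^mF\|\le C\|F\|_\infty+\Big(\frac{1+\theta}2\Big)^m\|F\|,$$
and (8) follows.

**Invertibility.** The spectral radius of $L_{i\tau}$ is at most one. If 1 is in the spectrum, it is a boundary point and hence an approximate eigenvalue. Lemma 6 then gives vectors $v_k$ with norms bounded below.

Consider the elements g for which $gv_k-\chi(g)v_k\to0$ for some scalar χ(g). They form a subgroup, on which χ is a unitary character. By Lemmas 5 and 6, this subgroup is Γ and $\chi(\psi_n(x))=e^{i\tau r_n(x)}$ on periodic points. If τ≠0, a fixed power of this identity contradicts (M).

**(H2).** There is an integer combination of coded orbits whose class in $\Gamma^{\rm ab}$ is zero and whose total length ℓ is nonzero. Otherwise r would have the same periodic sums as some ξ∘ψ, contradicting (C) and $\bar r>0$. Let g∈[Γ,Γ] be the corresponding product of elements $\psi_n(x)^{\pm1}$.

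Apply Lemma 6 with ‖f‖=1 and ν small. Then ‖v‖≥c and $gv=e^{i\tau\ell}v+O(\nu^c)$. But every fixed element of Γ acts on v approximately as a scalar, and g is a product of commutators. So $gv=v+O(\nu^c)$.

For small τ this gives $|\tau|\le C\nu^c$. Hence $\|R(i\tau)\|\le C|\tau|^{-C_1}$. Together with (10) and (11), this proves (H2). ∎

## 7. High frequencies for contact flows

**Proposition 8.** Let φ be contact. For every ν>0,
$$\|R(s)\|_\tau\le C_\nu|\tau|^\nu\qquad(|\tau|\ge1,\ 0\le\operatorname{Re}s\le1).$$

The contraction argument follows Dolgopyat [Do]. The use of Liverani's lemma on Pesin sets follows Stoyanov [St], who proves stronger bounds for scalar operators. We need an infinite-dimensional twist, so we prove the weaker bound directly.

Write ω=(ω⁻,ω⁺). For a past ξ and futures x,x′ with $x_0=x_0'$, put
$$D(\xi;x,x')=\sum_{j\ge1}\big(r(\xi_{-j}\cdots\xi_{-1}x)-r(\xi_{-j}\cdots\xi_{-1}x')\big).$$
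When $\omega_0=\omega_0'$, define
$$\mathcal T(\omega,\omega')=D(\omega^-;\omega^+,\omega'^+)-D(\omega'^-;\omega^+,\omega'^+).$$
Up to sign, this is the temporal distance at $z=\mathsf x(\omega)$ of the two points
$$\varphi_{D(\omega^-;\omega^+,\omega'^+)}\mathsf x(\omega^-,\omega'^+)\in W^{uu}(z),\qquad\mathsf x(\omega'^-,\omega^+)\in W^{ss}(z).$$
Write these points as $\exp^u_zu_0$ and $\exp_z^sv_0$, using the exponential maps of the leaves. Let α be the contact form. Liverani's Lemma B.7 [Li], which sharpens a lemma of Katok and Burns, gives ϑ>0 such that for small $u_0,v_0$,
$$|\mathcal T|=|d\alpha(u_0,v_0)|+O\big(\max(|u_0|,|v_0|)^{2+\vartheta}\big).\tag{13}$$

Let $\mathbb E_n$ denote expectation when ω has law μ, and ω′ has law μ conditioned to agree with ω in positions −n,…,n.

**Lemma 9.** For every ν>0 and all large |τ|, there is n with $\mathbb E_n|1-e^{i\tau\mathcal T}|^2\ge|\tau|^{-\nu}$.

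*Proof.* Put $z_j=\mathsf x(\sigma^j\omega)$. For i≤j, let $A_{ij}:E^u(z_j)\to E^u(z_i)$ be the derivative of the backward flow. Let −λ<0 be its top Lyapunov exponent. Fix a small ν′>0 and put $K=e^{\nu'n}$.

By Oseledets–Pesin regularity, with probability tending to one,
$$K^{-1}e^{-\lambda(j-i)}\le\|A_{ij}\|\le Ke^{-\lambda(j-i)}\qquad(-n\le i\le j\le n).\tag{14}$$
The forward derivatives on $E^s$ are the adjoints of the $A_{ij}$ for the nondegenerate pairing dα. They obey the same bounds up to constants.

Fix a cylinder whose image lies in the interior of a rectangle. By mixing, the set of ω satisfying (14), with both $\sigma^{n}\omega$ and $\sigma^{-n}\omega$ in that cylinder, has measure bounded below. Fix such an ω.

Put $\varrho=K^{-6}$, and take $u\in E^u(z_n)$ and $v\in E^s(z_{-n})$ of norm at most ϱ. Flow $\exp^uu$ backwards and $\exp^sv$ forwards. Let $u_j$ and $v_j$ be their coordinates at $z_j$. The one-step maps are uniformly C², so
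$$u_i=A_{in}u+\sum_{j>i}A_{i,j-1}O(|u_j|^2).$$
Downward induction gives $|u_j|\le2K\varrho e^{-\lambda(n-j)}$ and
$$u_0=A_{0n}u+O(K^3\varrho^2e^{-\lambda n}).$$
The analogous bounds hold for v.

By the Markov property and the choice of cylinder, every such pair $(u_0,v_0)$ arises from some ω′ agreeing with ω on [−n,n]. If 14ν′<ϑλ, then (13) and the invariance of dα give
$$|\mathcal T|=|d\alpha(A_{-n,n}u,v)|+O(K^{-14}e^{-2\lambda n}).$$
Choose u and v of norm ϱ/2 maximizing the bilinear term. By (14), all pairs within ϱ/16 of this pair satisfy
$$cK^{-13}e^{-2\lambda n}\le|\mathcal T|\le e^{-2\lambda n}.\tag{15}$$

Changing ω′ outside [−n−l,n+l] moves (u,v) by $O(\theta^l)$. So (15) is guaranteed by prescribing O(log K) further symbols of ω′. By the Gibbs property, this has conditional probability at least $K^{-C}$, with C independent of ν′.

Take $n=\lceil\log|\tau|/(2\lambda)\rceil$. The expectation is then at least $cK^{-C-26}$, which suffices when ν′ is small. ∎

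*Proof of Proposition 8.* By Proposition 7 and (11), we may assume s=iτ with |τ| large. Let ν<1, $\|f\|_\tau\le1$, and $l=\lceil C'\log|\tau|\rceil$ with C′ large. Put
$$\mathcal Z(\omega)=e^{-i\tau r_l(y)}\psi_l(y)f(y),\qquad y=(\sigma^{-l}\omega)^+.$$
Its conditional expectation given ω⁺ is $F=L_s^lf$. Thus $e_0=1-\int\|F\|^2d\mu$ bounds both $\int\|\mathcal Z-F\|^2d\mu$ and $\int(1-\|F\|)^2d\mu$. Moreover,
$$\mathcal Z(\xi,x)=e^{-i\tau D(\xi;x,x')}\mathcal Z(\xi,x')+O(|\tau|\theta^l).$$
Using this for ξ=ω⁻ and ξ=ω′⁻, we get
$$|1-e^{i\tau\mathcal T}|\le\sum\|\mathcal Z-F\|+2\big(1-\|F(\omega'^+)\|\big)+O(|\tau|\theta^l).$$
The sum is over the four combinations of a past and a future. By the Gibbs property, each combination has law at most Cμ, uniformly in n. Lemma 9 gives $e_0\ge c|\tau|^{-\nu}$.

The spectral gap of $L^{(0)}$ now gives, pointwise,
$$\|L_s^{2l}f\|^2\le(L^{(0)})^l\|F\|^2\le1-e_0+O(|\tau|e^{-cl}).$$
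By (10), the seminorm part of $\|L_s^{2l}f\|_\tau$ is at most 3/4. Hence $\|L_s^{2l}\|_\tau\le1-c|\tau|^{-\nu}$, and $\|R(s)\|_\tau\le C|\tau|^\nu\log|\tau|$. Since ν is arbitrary, the proposition follows. ∎

## 8. Counting

For Re s>0 put
$$Z(s)=\sum_{n\ge1}\sum_{\sigma^nx=x}r(x)e^{-(h+s)r_n(x)}\mathbf 1_{\psi_n(x)}.$$
Then Z(s)(γ) is the Laplace transform of a positive measure $m_\gamma$. Put $m_{\mathcal C}=\sum_{\gamma\in\mathcal C}m_\gamma$. If the j-th iterate of a prime coded orbit of length ℓ has class in 𝒞, it contributes mass $\ell e^{-hj\ell}$ at jℓ. So, for some h″<h and uniformly in 𝒞,
$$\pi(T,\mathcal C)=\int_{t\le T}\frac{e^{ht}}t\,dm_{\mathcal C}(t)+O(e^{h''T}).\tag{16}$$
The prime orbit theorem gives $m_\Gamma([0,t])=O(t)$. Also, $m_\gamma([0,t])=0$ unless |γ|≤Ct.

We now use Ruelle's telescoping argument. For each admissible word $w=w_0\cdots w_m$, choose a point $x_w$ in its cylinder. When m≥1 and $w_m=w_0$, choose the point fixed by $\sigma^m$. The n-th term of Z is then
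$$\sum_{w=w_0\cdots w_n}L_s^n(r1_w\otimes\mathbf 1_e)(x_w).$$
Put $\alpha_wf=f(x_w)-f(x_{w_0\cdots w_{m-1}})$, omitting the second term when m=0. Put $\beta_w(s)v=L_s^{\max(m,1)}(r1_w\otimes v)$. Telescoping in m and summing over n gives
$$Z(s)=\sum_w\alpha_wR(s)\beta_w(s)\mathbf 1_e.$$

We have $\|\alpha_w\|\le C\theta^m$. For m≥1, $\beta_w$ involves a single inverse branch. Bounded distortion gives $\|\beta_w\|_{\rm loc}\le Ce^{C\eta m}\mu[w]$ and, for 0≤Re s≤1,
$$\|\partial_s^j\beta_w\|\le C_j(1+m)^j\langle\tau\rangle\mu[w].$$
Thus the rearrangement is absolutely convergent, and
$$\|\partial_s^jZ(s)\|\le C_j\langle\tau\rangle^2(1+\|R(s)\|_\tau)^{j+1}.\tag{17}$$

For small η we may sum Theorem 2 over w. For every bounded holomorphic f on |s|<η, we obtain
$$I_T[\chi fZ](\gamma)=\sum_{j<N}\varepsilon^{d+j}k_j^f(\delta_\varepsilon\gamma)+O(\|f\|_\infty\varepsilon^{d+N}),\tag{18}$$
with $(k^f_j)$ admissible. Since $\alpha_w(1)=0$ for m≥1, only one-letter words contribute to $k_0^f$. Their values $\mu(r1_w)$ sum to $\bar r$, so $k_0^f=f(0)p$.

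### Proof of Theorem A

Put $S(T)=\varepsilon^dS_p(\varepsilon)$. By Proposition 4, $S(T)\sim cT^{-(d-a)/2}(\log T)^b$.

Let u be a Schwartz function on ℝ with compactly supported Fourier transform û. Then
$$\int e^{1-t/T}u(T-t)\,dm_\gamma(t)=I_T[\hat u(\tau)Z](\gamma).$$
Write û as χ times a Taylor polynomial, plus a compactly supported remainder vanishing to high order at 0. By Proposition 7, (11), (17) and integration by parts, the remainder contributes $O(T^{-N})$, with N as large as we wish.

In the polynomial, substitute τ=−i(s−1/T) and use (18). This gives an expansion, uniform in γ, whose first coefficient is $(\int u)\,p$.

Sum it over the $O(T^d)$ elements γ∈𝒞 with |γ|≤2CT. The other elements contribute $O(T^{-\infty})$ to both sides. By Proposition 4, all terms after the first are o(S(T)). Hence
$$\frac1{S(T)}\int e^{1-t/T}u(T-t)\,dm_{\mathcal C}(t)\longrightarrow\int u .$$

Apply this to $u(t)e^{i\xi t}$ for a fixed such u>0. Lévy's continuity theorem shows that $m_{\mathcal C}(T-\cdot)/S(T)$ converges vaguely to Lebesgue measure. In particular, $m_{\mathcal C}([t-1,t])=O(S(t))$. Since S is regularly varying, dominated convergence in (16) gives
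$$\pi(T,\mathcal C)\sim\frac{e^{hT}S(T)}{hT}.\qquad∎$$

### Proof of Theorem B

Condition (M) was checked in §1. The function
$$N_{j,\gamma}(T)=\int_{t\le T}(T-t)^je^{ht}\,dm_\gamma(t)$$
is nondecreasing. Let ζ be a smooth probability density supported in (0,1) or in (−1,0), with Laplace transform $\tilde\zeta$. Rescale it to width $u=T^{-N'}$. For the two choices of support, the convolutions $N_{j,\gamma}*\zeta_u$ bound $N_{j,\gamma}$ from below and from above. Laplace inversion gives
$$e^{-hT}(N_{j,\gamma}*\zeta_u)(T)=I_T[f_uZ](\gamma),\qquad f_u(s)=\frac{j!\,\tilde\zeta(u(h+s))}{(h+s)^{j+1}}.$$

On the support of 1−χ, Propositions 7 and 8 and (17) give $\|\partial_s^JZ\|\le C_J\langle\tau\rangle^3$ for every J. The derivatives of $f_u$ are $O((1+u|\tau|)^{-5})$. This part of the integral is therefore $O(T^{-J}u^{-4})$ for every J, and is negligible.

Near 0 we have $f_u=f_0+O(u)$. Since N′ is arbitrary, $e^{-hT}N_{j,\gamma}(T)$ has the expansion (18) with $f=f_0$, uniformly in γ. For j=0 its first coefficient is p/h.

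Insert
$$\frac1t=\sum_{j<J}\frac{(T-t)^j}{T^{j+1}}+\frac{(T-t)^J}{tT^J}$$
into (16). The last term contributes $O(e^{hT}T^{1-J})$. Now sum the expansions over γ∈𝒞 with |γ|≤CT. This multiplies the error by $O(T^d)$, which we absorb by expanding further. Schwartz decay lets us restore the remaining γ to the sums.

The summed term of index j is $O(\varepsilon^j)$ uniformly in 𝒞, so the terms with j≥N can be moved into the error. Integer powers of 1/T preserve admissibility. This proves (1).

Proposition 4 turns (1) into (2). Finally, for central γ the functions $\varepsilon^jk_j(\delta_\varepsilon\gamma)$ are smooth and even in ε, which gives (3). ∎
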